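\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\tpi}{\frac{1}{2\pi i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\res}{Res}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The fourth moment of Dirichlet $L$-functions and holomorphic cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound long correlation sums of Kloosterman sums and the divisor function $d_4$ by a cubic moment that involves only holomorphic cusp forms. We deduce that the asymptotic formula for the fourth moment of Dirichlet $L$-functions holds unconditionally with error term $O(q^{-1/14+\eps})$, for every modulus $q\not\equiv2\mods4$. The exponents proved before were $1/20$ for primes and $11/448$ in general. For primes outside a very thin set we go beyond $1/14$, which is the best exponent known under the Ramanujan--Petersson conjecture.
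\end{abstract}

\maketitle

\section{Statement of results}

\subsection{Preliminaries}

Our starting point is the work of Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c \cite{B2} on the fourth moment of Dirichlet $L$-functions. Throughout, $q\geq3$ is an integer with $q\not\equiv2\mods4$. A star restricts a sum to primitive characters or to invertible residue classes, and $\varphi^*(q)\gg q^{1-\eps}$ is the number of primitive characters modulo $q$. We write $\zeta_n$ for the zeta function without its Euler factors at $p\mid n$. Implied constants may depend on $\eps$. Put
\[
E(q)=\frac1{\varphi^*(q)}\sums_{\chi\mods q}|L(\tfrac12,\chi)|^4-P_4(\log q;q),
\]
where $P_4(x;n)$ is the polynomial of degree $4$ in $x$ predicted in \cite{CFKRS}:
\begin{multline*}
P_4(x;n)=\frac18\sum_{\ma=0}^1\frac1{(2\pi i)^4}\oint\!\cdots\!\oint
\frac{\prod_{i\leq2<j}\zeta_n(1+z_i-z_j)}{\zeta_n(2+z_1+z_2-z_3-z_4)}\\
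\times\prod_{j=3}^4\Bigl(\frac{\pi}{e^x}\Bigr)^{z_j}
\frac{\Gamma(\frac14+\frac{\ma-z_j}2)}{\Gamma(\frac14+\frac{\ma+z_j}2)}
\prod_{i<j}(z_i-z_j)^2\,\frac{dz_1\cdots dz_4}{(z_1z_2z_3z_4)^4}.
\end{multline*}
The contours are small circles around $0$. Taking their radius to be $\eps$, we see that, coefficient by coefficient,
\begin{equation}\label{stable}
P_4(x;n)\ll n^\eps,\qquad P_4(x;n\ell)-P_4(x;n)\ll(n\ell)^\eps\ell^{-1}\quad(\ell\text{ prime}).
\end{equation}
For prime $q$ one may therefore use the fixed polynomial $P_4(x;1)$, and one may also include the principal character. Young \cite{Y} obtained the first power saving, $E(q)\ll q^{-5/512+\eps}$ for prime $q$. The strongest bounds proved so far are the following.

\begin{theorem}\label{known}
\emph{(1) (Blomer--Fouvry--Kowalski--Michel--Mili\'cevi\'c \cite{B2})} For prime $q$, one has $E(q)\ll q^{-1/20+\eps}$.

\emph{(2) (Wu \cite[Theorems 1.1 and 1.3]{Wu})} For all $q$, one has $E(q)\ll q^{-(1-6\theta)/14+\eps}$, where $\theta$ is any admissible exponent towards the Ramanujan--Petersson conjecture for Maa{\ss} forms. With $\theta=7/64$ this gives $E(q)\ll q^{-11/448+\eps}$.
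\end{theorem}

Both proofs lose a power of $q$ because the $q$-th Hecke eigenvalue of a Maa{\ss} form might be large. We show that Maa{\ss} forms can be avoided when even and odd characters are summed together. Holomorphic forms take their place, and Deligne's theorem applies to them.

\subsection{Two bounds for correlation sums}

Let $\tau(\chi)$ be the Gauss sum and $S(m,n;c)$ the Kloosterman sum, and define
\[
K_q(n)=q^{-3/2}\sums_{\chi\mods q}\tau(\bar\chi)^2\chi(n).
\]
For a prime $q\nmid n$, this is $q^{-1/2}S(n,1;q)+O(1/q)$. The main new estimate concerns sums of length greater than $q^2$. The minus sign in it is essential to the proof.

\begin{proposition}\label{long}
There is a fixed smooth function $W$ on $(0,\infty)$, with $W(x)\ll\min(x,1/x)^{99}$ and $\int_0^\infty W(x)\,dx/x=1$, such that for all $q$ and all $T\geq1$ we have
\[
\mathcal S_q(T):=\frac1{\sqrt q}\sum_{n\geq1}\frac{d_4(n)K_q(-n)}{\sqrt n}\,W\Bigl(\frac n{q^2T^2}\Bigr)\ll(qT)^\eps\Bigl(\frac T{q^{1/2}}+\frac1{T^2}\Bigr).
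\]
\end{proposition}

For short sums we use a consequence of the bilinear bounds of Kerr, Shparlinski, Wu and Xi \cite{KSWX}. These bounds play the same role in \cite{Wu}.

\begin{proposition}\label{short}
Let $X_1,\dots,X_4\geq1$ with $X=X_1X_2X_3X_4\leq q^{3/2}$. For $1/2\leq\re w\leq10$ we have
\[
\frac1{\sqrt q}\sum_{X_i\leq m_i<2X_i}\frac{K_q(\pm m_1m_2m_3m_4)}{(m_1m_2m_3m_4)^w}\ll q^\eps|w|X^{1/2-\re w}\Bigl(\frac{X^{3/8}}{q^{1/2}}+\frac1{q^{1/12}}\Bigr).
\]
\end{proposition}

\subsection{Applications}

Our main result improves both parts of Theorem \ref{known}.

\begin{theorem}\label{main}
For every integer $q\geq3$ with $q\not\equiv2\mods4$ and every $\eps>0$, we have
\[
\frac1{\varphi^*(q)}\sums_{\chi\mods q}|L(\tfrac12,\chi)|^4=P_4(\log q;q)+O(q^{-1/14+\eps}),
\]
where the implied constant depends only on $\eps$.
\end{theorem}

\begin{remark}
Under the Ramanujan--Petersson conjecture, \cite{B2} gives the exponent $1/16$ and \cite{Wu} gives $1/14$. A remark after \cite[Theorem 1.1]{Wu} asserts $1/14$ unconditionally for prime $q$, on the ground that \cite{B1,B2} remove the dependence on $\theta$. That removal has a price. In the notation of those papers it replaces $q^\theta(N/qM)^{1/2}$ by $(N/qM)^{1/4}$, and this leads back to $1/20$. The later paper \cite{GWZ} records $1/20$ as the best known exponent for primes.
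\end{remark}

\begin{remark}
By the functional equation, the fourth moment is formally $q^{-1/2}\sum_nd_4(n)K_q(-n)n^{-1/2}$. Only one sign occurs, whereas characters of a single parity would produce both $K_q(n)$ and $K_q(-n)$. The range $n\asymp q^2T^2$ of this series turns out to be essentially
\begin{equation}\label{sketch}
\frac1{q^{1/2}T}\sum_{k\asymp T}\ \sum_{f\text{ of weight }k}\lambda_f(q)L(\tfrac12,f)^3.
\end{equation}
We use this for $q^{1/16}\leq T\leq q^{3/7}$. Larger $T$ are covered by Proposition \ref{short}, and smaller $T$ by the divisor estimate of \cite{DFI}, which rests on Weil's bound. Theorem \ref{known}(2) is used only to identify the main term.

Relations between fourth and cubic moments go back to Motohashi \cite{Mo}. For versions with Dirichlet characters see \cite{Y,Pe,BHKM} and especially Kwan \cite{Kw}, who treats Maa{\ss} forms twisted by an arbitrary Hecke eigenvalue. The sequence of trace formula, Voronoi summation and additive reciprocity used below is familiar from \cite{BK,BHKM}. Our contribution is the observation that the holomorphic spectrum suffices at the central point, and the passage to primitive characters of any modulus without loss.
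\end{remark}

The conjecture of \cite{CFKRS} is $E(q)\ll q^{-1/2+\eps}$, and we do not reach it. To pass $1/14$ one would like cancellation in \eqref{sketch} for $T$ near $q^{3/7}$. We cannot prove this for every $q$, but we can show that it fails very rarely.

\begin{theorem}\label{thin}
Let $1/14\leq\eta\leq1/12$ and $\eps>0$. The number of primes $Q<q\leq2Q$ such that $|E(q)|>q^{-\eta+\eps}$ is $O(Q^{(28\eta-2)/3})$.
\end{theorem}

Thus, for any $\delta>0$, an exponent larger than $1/14$ holds with $O(Q^\delta)$ exceptions. The exponent $1/12$ holds with $O(Q^{1/9})$ exceptions.

\section{Correlation sums of Kloosterman sums and holomorphic cusp forms}\label{sec2}

In this section we prove Proposition \ref{long}.

\subsection{The test function}

Let $\ma\in\{0,1\}$ denote the parity of a character, and put
\[
\kappa_\ma(w)=(2\pi)^{-w}\Gamma(w)\bigl(e^{i\pi w/2}+(-1)^\ma e^{-i\pi w/2}\bigr),\qquad \rho_\ma(w)=(-1)^\ma\kappa_\ma(w)^2.
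\]
For $\chi$ primitive modulo $q$ we have
\begin{equation}\label{FE}
\tau(\bar\chi)L(1-w,\chi)=q^w\kappa_\ma(w)L(w,\bar\chi),\qquad\kappa_\ma(w)\kappa_\ma(1-w)=(-1)^\ma.
\end{equation}
In particular,
\begin{equation}\label{rho}
\rho_\ma(w)\rho_\ma(1-w)=1,\qquad\rho_0(\tfrac12)=\rho_1(\tfrac12)=1.
\end{equation}
The entire functions
\[
\mathcal F_\ma(w)=\frac1q\sums_{\substack{\chi\mods q\\\chi(-1)=(-1)^\ma}}L(w,\chi)^2L(1-w,\bar\chi)^2
\]
satisfy $\mathcal F_\ma(w)=\mathcal F_\ma(1-w)$ and the classical bound $\mathcal F_\ma(\frac12+it)\ll q^\eps(1+|t|)^2$. By \eqref{FE}, for $\re w<0$ we have
\begin{equation}\label{FK}
\rho_\ma(w)\mathcal F_\ma(w)=\frac{q^{1/2-2w}}2\sum_{n\geq1}\frac{d_4(n)}{n^{1-w}}\bigl(K_q(-n)+(-1)^\ma K_q(n)\bigr).
\end{equation}

Fix a non-zero smooth function $\psi\geq0$ supported in $[1,2]$, and let $\Psi(u)=\int\psi(y)y^{-u}dy$. We introduce an auxiliary variable $s$ with $0<\re s<2$. All estimates are locally uniform in $s$. Define
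\[
g_s(w)=c_0\,\Gamma(u)\sin\Bigl(\frac{\pi u}2\Bigr)\Psi(u)\prod_{j=1}^{400}(u+j)\prod_{j=0}^{100}(w+j)^3,\qquad u=2-2s-2w.
\]
We write $g=g_{1/2}$ and choose $c_0$ so that $g(\frac12)=1$. In the strip $|\re w|\leq100$, both $g_s(w)$ and $\Gamma(w)^3g_s(w)$ are holomorphic, and $g_s(w)$ decays faster than any power of $|w|$. The function $W(x)=\tpi\int_{(1/2)}g(w)x^{w-1/2}dw$ therefore has the size and the integral required in Proposition \ref{long}. By \eqref{FK},
\begin{equation}\label{SF}
\mathcal S_q(T)=\sum_\ma\tpi\int_{(1/2)}\rho_\ma(w)\mathcal F_\ma(w)g(w)T^{1-2w}\,dw.
\end{equation}

The point of this choice is that the function
\[
\Phi_s(x)=\tpi\int_{(-1)}g_s(w)x^{2s+2w-2}\,dw
\]
is exactly a Neumann series; compare \cite[\S5.5]{Iw}. From now on $k$ runs over positive even integers.

\begin{lemma}\label{neumann}
For $T\geq1$ and $x>0$ we have $\Phi_s(x/4\pi T)=\sum_k\alpha_k(s)J_{k-1}(x)$, where the $\alpha_k(s)$ are holomorphic in $s$ and satisfy
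\[
\alpha_k(s)\ll_A(1+k/T)^{-A},\qquad\alpha_2(s)=0,\qquad\sum_ki^k\alpha_k(s)=0.
\]
\end{lemma}

\begin{proof}
Multiplying $\Psi(u)$ by $u$ amounts to replacing $\psi$ by $(y\psi)'$. Hence
\[
g_s(w)=2\Gamma(u)\sin(\pi u/2)\int\psi_s(y)y^{-u}dy,
\]
where $\psi_s$ is smooth, supported in $[1,2]$ and polynomial in $s$. The factor $u+1$ gives $\int\psi_s(y)y\,dy=0$. By Mellin inversion, $\Phi_s(x)=\int\psi_s(y)\sin(xy)dy$. The identity $\sin(x\sin\vartheta)=2\sum_kJ_{k-1}(x)\sin((k-1)\vartheta)$ now gives the expansion, with
\[
\alpha_k(s)=2\int\psi_s(y)\sin\Bigl((k-1)\arcsin\frac y{4\pi T}\Bigr)dy.
\]
So $\alpha_2(s)=0$, and the bound follows by partial integration. The last claim follows from Abel's theorem, because
\[
\sum_ki^kt^{k-1}\sin((k-1)\vartheta)=-\operatorname{Im}\frac{te^{i\vartheta}}{1+t^2e^{2i\vartheta}}\longrightarrow0\qquad(t\to1^-)
\]
uniformly for $|\vartheta|\leq1$.
\end{proof}

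\subsection{A cubic moment}

Let $r,a,b$ be pairwise coprime positive integers, and let $N=ab$. We write cusp forms of weight $k$ on $\Gamma_0(N)$ as
\[
f(z)=\sum_{n\geq1}\hat f(n)\Bigl(\frac{(4\pi n)^{k-1}}{\Gamma(k-1)}\Bigr)^{1/2}e(nz).
\]
Let $\sigma_a$ be the Atkin--Lehner involution attached to $a$. For $k\geq4$ and any orthonormal basis $\mathcal B_k$, the Petersson formula at the cusps $\infty$ and $\sigma_a\infty$ reads (see \cite[Theorem 3.6]{Iw} and \cite[(1.6)]{DI})
\begin{equation}\label{pet}
\sum_{f\in\mathcal B_k}\overline{\hat f(m)}\,\widehat{f|\sigma_a}(n)=\delta_{a=1}\delta_{m=n}+2\pi i^{-k}\sum_{\substack{b\mid c\\(c,a)=1}}\frac{S(\bar an,m;c)}{c\sqrt a}J_{k-1}\Bigl(\frac{4\pi\sqrt{mn}}{c\sqrt a}\Bigr).
\end{equation}

We choose $\mathcal B_k$ so that each $f$ lies in the old class of a newform $f^*$ of level dividing $N$. Then $f|\sigma_a$ lies in the same class. By the orthonormal basis of \cite[\S5]{BM} and the bound of \cite{HL}, any form $f$ of norm $1$ in this class satisfies
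\begin{equation}\label{old}
\hat f(n)=\sum_{\ell\mid(n,N)}\xi_f(\ell)\,\ell^{1/2}\lambda_{f^*}(n/\ell),\qquad\xi_f(\ell)\ll(kN)^{-1/2+\eps}.
\end{equation}
Here $|\lambda_{f^*}(n)|\leq d(n)$ by Deligne's theorem. We also need the standard bound
\begin{equation}\label{L4}
\sum_{k\leq K}\sum_{f\in\mathcal B_k}\bigl(1+|L(\tfrac12,f^*)|^4\bigr)\ll(K^2N)^{1+\eps}.
\end{equation}
It follows from the large sieve inequality \cite[Theorem 2]{DI}, applied to the approximate functional equation of $L(\frac12,f^*)^2$, which has length at most $(K^2N)^{1+\eps}$.

For $3/2<\re s<2$, put
\[
\mathcal C(s)=\sum_k\frac{i^k\alpha_k(s)}{2\pi}\sum_{f\in\mathcal B_k}\zeta_N(2s)\sum_{n,h\geq1}\frac{d(n)\,\widehat{f|\sigma_a}(n)\,\overline{\hat f(rh)}}{(nh)^s}.
\]

\begin{lemma}\label{cubic}
The function $\mathcal C(s)$ extends holomorphically to $0<\re s<2$, and $\mathcal C(\frac12)\ll(rNT)^\eps\,T$.
\end{lemma}

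\begin{proof}
Insert \eqref{old} for $f|\sigma_a$ and for $f$. Since $(r,N)=1$, the term attached to $f$ is a sum over $\ell,\ell'\mid N$ of the products
\[
(\ell\ell')^{1/2-s}\Bigl(\zeta_N(2s)\sum_n\frac{d(\ell n)\lambda_{f^*}(n)}{n^s}\Bigr)\Bigl(\sum_h\frac{\lambda_{f^*}(rh)}{h^s}\Bigr),
\]
with coefficients $O((kN)^{-1+\eps})$. The two brackets are Euler products that agree with $L(s,f^*)^2$ and $L(s,f^*)$ at all $p\nmid rN$. By Deligne's bound, the two quotients are holomorphic for $\re s>0$ and are $O((rN)^\eps)$ at $s=\frac12$. The continuation follows from the decay of $\alpha_k(s)$. By \eqref{L4},
\[
\mathcal C(\tfrac12)\ll\sum_k|\alpha_k(\tfrac12)|\frac{(krN)^\eps}{kN}\sum_{f\in\mathcal B_k}|L(\tfrac12,f^*)|^3\ll(rNT)^\eps\,T.\qedhere
\]
\end{proof}

\subsection{Reciprocity}

We now compute $\mathcal C(s)$ for $3/2<\re s<2$ by means of \eqref{pet}. All sums converge absolutely, since $J_{k-1}(x)\ll\min(1,x^3)$ uniformly for $k\geq4$. By Lemma \ref{neumann} the diagonal term vanishes, and
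\begin{equation}\label{geom}
\mathcal C(s)=\zeta_N(2s)\sum_{\substack{b\mid c\\(c,a)=1}}\frac1{c\sqrt a}\sum_{n,h\geq1}\frac{d(n)S(\bar an,rh;c)}{(nh)^s}\Phi_s\Bigl(\frac{\sqrt{nrh}}{c\sqrt a\,T}\Bigr).
\end{equation}

Let $D(w,t)=\sum_{m\geq1}d(m)e(mt)m^{-w}$ and $F(w,t)=\sum_{h\geq1}e(ht)h^{-w}$. Opening the Kloosterman sum, we write the sum over $n,h$ as
\[
\tpi\int_{(-1)}g_s(w)\Bigl(\frac r{ac^2T^2}\Bigr)^{s+w-1}\sums_{x\mods c}D\Bigl(1-w,\frac{\overline{ax}}c\Bigr)F\Bigl(1-w,\frac{rx}c\Bigr)dw.
\]
The product $DF$ has a pole of order at most $3$ at $w=0$, which is cancelled by $g_s$. We move the contour to $\re w=2$ and apply the functional equations of Estermann \cite[Lemma 1.1]{Ju} and Hurwitz:
\begin{align*}
D\Bigl(1-w,\frac{\overline{ax}}c\Bigr)&=\frac{2\Gamma(w)^2}{(2\pi)^{2w}}c^{2w-1}\Bigl(D\Bigl(w,\frac{ax}c\Bigr)+\cos(\pi w)D\Bigl(w,-\frac{ax}c\Bigr)\Bigr),\\
F\Bigl(1-w,\frac{rx}c\Bigr)&=\frac{\Gamma(w)}{(2\pi)^w}c^w\sum_\pm e^{\pm i\pi w/2}\sum_{\substack{l\geq1\\l\equiv\pm rx\mods c}}l^{-w}.
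\end{align*}
In the terms with $l\equiv-rx$ we replace $x$ by $-x$. With
\[
\gamma_\pm(w)=\frac{\Gamma(w)^3}{(2\pi)^{3w}}\bigl(3e^{\pm i\pi w/2}+e^{\mp3i\pi w/2}\bigr),\qquad U_\pm(\xi)=\tpi\int_{(2)}g_s(w)\gamma_\pm(w)\xi^{-w}dw,
\]
formula \eqref{geom} becomes the absolutely convergent sum
\begin{multline}\label{dual}
\mathcal C(s)=\frac{\zeta_N(2s)}{\sqrt a}\Bigl(\frac r{aT^2}\Bigr)^{s-1}\sum_\pm\sum_{\substack{b\mid c\\(c,a)=1}}\frac1{c^{2s}}\\
\times\sums_{x\mods c}\ \sum_{\substack{l,m\geq1\\l\equiv rx\mods c}}d(m)\,e\Bigl(\pm\frac{amx}c\Bigr)U_\pm\Bigl(\frac{T^2aml}{rc}\Bigr).
\end{multline}

Expand $\zeta_N(2s)=\sum_{(t,N)=1}t^{-2s}$ and replace $(c,x,l)$ by $(tc,tx,tl)$. This absorbs the zeta factor and relaxes $(x,c)=1$ to $(x,c,N)=1$. The latter condition is equivalent to $(l,b)=1$. Next, the equation $rx-cy=l$ gives a bijection between the classes $x\mods c$ with $rx\equiv l\mods c$ and the classes $y\mods r$ with $cy\equiv-l\mods r$. Under this bijection,
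\[
e\Bigl(\pm\frac{amx}c\Bigr)=e\Bigl(\pm\frac{amy}r\Bigr)e\Bigl(\pm\frac{aml}{rc}\Bigr).
\]
We attach the last factor to the weight, and set
\[
\widetilde U_\pm(w)=\int_0^\infty U_\pm(\xi)e(\pm\xi/T^2)\xi^{w-1}d\xi.
\]
Contour shifts give $(\xi\partial_\xi)^jU_\pm(\xi)\ll_j\min(\xi,1/\xi)^{100}$. Moreover $(\xi\partial_\xi)^j(e(\pm\xi/T^2)-1)\ll_jT^{-2}\xi(1+\xi)^j$. Hence $\widetilde U_\pm$ is holomorphic in $s$ and $w$ for $|\re w|\leq4$, and there partial integration gives
\begin{equation}\label{Ut}
\widetilde U_\pm(w)=g_s(w)\gamma_\pm(w)+O\bigl(T^{-2}(1+|w|)^{-50}\bigr).
\end{equation}
By Mellin inversion, \eqref{dual} becomes
\[
\mathcal C(s)=\frac1{\sqrt a}\sum_\pm\tpi\int_{(2)}\widetilde U_\pm(w)\Bigl(\frac r{aT^2}\Bigr)^{s+w-1}\mathcal Z_\pm(w,2s-w)\,dw,
\]
where
\[
\mathcal Z_\pm(w,w')=\sum_{y\mods r}D\Bigl(w,\pm\frac{ay}r\Bigr)\sum_{\substack{l\equiv-cy\mods r\\b\mid c,\ (c,a)=(l,b)=1}}\frac1{l^wc^{w'}}.
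\]

This is a finite combination of products of Hurwitz zeta functions. It is meromorphic, it grows at most like $|w|^4$ in the ranges used next, and its only poles are at $w=1$ and, simply, at $w'=1$. We move the contour to $\re w=3$, crossing the pole at $w=2s-1$. The new integral is holomorphic for $0<\re s<2$, and so is the residue, except possibly at $s=1$. We may therefore set $s=\frac12$, and we do so from now on. For a pair of functions $\mathcal Y=(\mathcal Y_+,\mathcal Y_-)$ write
\[
\Lambda[\mathcal Y]=\sum_\pm\Bigl(\tpi\int_{(3)}dw-\res_{w=0}\Bigr)\widetilde U_\pm(w)T^{1-2w}\mathcal Y_\pm(w).
\]
This linear form depends on $T$, but not on $r,a,b$. We have proved that
\begin{equation}\label{recip}
\sqrt r\,\mathcal C(\tfrac12)=\Lambda\bigl[(r/a)^w\mathcal Z(w,1-w)\bigr].
\end{equation}

Let $v$ be a positive rational number with numerator and denominator prime to $r$. Define, by continuation in the two variables $w$ and $w'$,
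\[
\mathcal Y_\pm(w;r,v)=r^wv^{1/2-w}\sum_{y\mods r}D\Bigl(w,\pm\frac{vy}r\Bigr)\sum_{l\equiv-cy\mods r}\frac1{l^wc^{w'}}\bigg|_{w'=1-w},
\]
where $v$ is read modulo $r$ inside $D$. Let $\mathcal Y^*_\pm$ be the same sum restricted to $(y,r)=1$. Sorting by $(y,r)$ gives $\mathcal Y(w;r,v)=\sum_{r'\mid r}\mathcal Y^*(w;r',v)$.

Remove the conditions $(c,a)=(l,b)=1$ in \eqref{recip} with the M\"obius function, writing $c=ba_1c'$ and $l=b_1l'$. This gives
\begin{equation}\label{CY}
\sqrt{abr}\,\mathcal C(\tfrac12)=\sum_{a_1\mid a}\sum_{b_1\mid b}\frac{\mu(a_1)\mu(b_1)}{\sqrt{a_1b_1}}\Lambda\Bigl[\mathcal Y\Bigl(w;r,\frac{a/a_1}{b/b_1}\Bigr)\Bigr].
\end{equation}
By Lemma \ref{cubic} and M\"obius inversion in $a$, $b$ and $r$, we conclude that
\begin{equation}\label{Ybound}
\Lambda\bigl[\mathcal Y^*(w;r,a/b)\bigr]\ll(abrT)^\eps(abr)^{1/2}\,T
\end{equation}
for all pairwise coprime $r,a,b$.

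\subsection{Isolating the primitive characters}

For a primitive character $\chi$ of conductor $q_\chi\geq1$, put
\[
\mathcal L_\pm(w,\chi)=\chi(\mp1)\tau(\bar\chi)q_\chi^{w-1}L(w,\chi)^3L(1-w,\bar\chi).
\]

\begin{lemma}\label{isolate}
There are constants $C(r,a,b)\ll q^\eps(ab)^{-1/2}$, indexed by pairwise coprime $r\mid q$ and $a,b\mid q^2$, such that
\[
\sums_{\chi\mods q}\mathcal L_\pm(w,\chi)=\sum_{r,a,b}C(r,a,b)\,\mathcal Y^*_\pm(w;r,a/b).
\]
\end{lemma}

\begin{proof}
For primitive $\chi$ with $q_\chi\mid r$, let $r_0=r/q_\chi$, $X_p=\chi(p)p^{-w}$ and $X_p'=\bar\chi(p)p^{w-1}$. Put
\[
B_{p,i}=1-X_pX_p'+i(1-X_p)(1-X_p'),\qquad B_r(\chi)=\prod_{p^i\|r_0,\ i\geq1}B_{p,i}.
\]
Let $(y,r)=1$. In the sum over $l,c$ that defines $\mathcal Y^*$, we extract $\delta=(l,r)=(c,r)$ and detect the congruence by characters modulo $r/\delta$. The sum becomes
\[
\sum_{q_\chi\mid r}\bar\chi(-y)L(w,\chi)L(1-w,\bar\chi)\sum_{\delta\mid r_0}\frac1{\delta\varphi(r/\delta)}\prod_{p\mid r/\delta}(1-X_p)(1-X_p'),
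\]
where $\chi$ runs over primitive characters. Evaluated prime by prime, the sum over $\delta$ equals $B_r(\chi)/\varphi(r)$.

By the formula for imprimitive Gauss sums \cite[Lemma 3.1.3]{Mi},
\begin{align*}
\sums_{y\mods r}\bar\chi(y)D\Bigl(w,\frac yr\Bigr)&=\tau(\bar\chi)\sum_{\delta\mid r_0}\delta^{1-w}\mu\Bigl(\frac{r_0}\delta\Bigr)\bar\chi\Bigl(\frac{r_0}\delta\Bigr)\sum_m\frac{d(\delta m)\chi(m)}{m^w}\\
&=\tau(\bar\chi)\,r_0^{1-w}B_r(\chi)L(w,\chi)^2.
\end{align*}
The last step uses $\sum_{j\geq0}(i+j+1)X^j=(1+i(1-X))(1-X)^{-2}$. Therefore
\begin{equation}\label{Ychar}
\frac{\varphi(r)}r\mathcal Y^*_\pm(w;r,v)=\sum_{q_\chi\mid r}\chi(v)v^{1/2-w}B_r(\chi)^2\mathcal L_\pm(w,\chi).
\end{equation}

We invert this relation one prime at a time. Let $q_\chi\mid q$, $p^\nu\|q$ and $p^t\|q_\chi$. For $0\leq j\leq\nu$, let $Y_j$ be the factor at $p$ of $\delta_{q_\chi\mid r}B_r(\chi)^2$ when $p^j\|r$. Explicitly, $Y_0=\delta_{t=0}$, and for $j\geq1$,
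\[
Y_j=\begin{cases}0&\text{if }t>j,\\(j-t+1)^2&\text{if }1\leq t\leq j,\\A_j(\chi(p)p^{1/2-w})&\text{if }t=0,\end{cases}
\]
where
\[
A_j(Z)=\bigl(1-p^{-1}+j(1-p^{-1/2}Z)(1-p^{-1/2}Z^{-1})\bigr)^2.
\]
The coefficient of $Z^i$ in $A_j$ is $O(j^2p^{-|i|/2})$, and it vanishes for $|i|>2$.

The power series $\sum_i\beta_ix^i=(1-x)^3/(1+x)$ has $|\beta_i|\leq8$, and it is the inverse of $\sum_i(i+1)^2x^i$. Hence
\[
\delta_{t=\nu}=\sum_{j=1}^\nu\beta_{\nu-j}\bigl(Y_j-Y_0A_j(\chi(p)p^{1/2-w})\bigr),
\]
where the term with $Y_0$ is read as $0$ if $t\geq1$. Multiply these identities over $p\mid q$ and expand. This expresses $\delta_{q_\chi=q}$ as a combination of the functions $\delta_{q_\chi\mid r}B_r(\chi)^2\chi(a/b)(a/b)^{1/2-w}$, with $r,a,b$ as in the statement and with coefficients $O(q^\eps(ab)^{-1/2})$. The lemma follows from \eqref{Ychar}.
\end{proof}

We can now complete the proof of Proposition \ref{long}. By \eqref{FE},
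\[
\sums_{\chi\mods q}\mathcal L_\pm(w,\chi)=q\sum_\ma(\mp1)^\ma\kappa_\ma(1-w)\mathcal F_\ma(w).
\]
The left-hand side is entire. So when we apply $\Lambda$ there is no residue, and we may integrate on $\re w=\frac12$, where $|\kappa_\ma|=1$. The binomial theorem gives $\sum_\pm(\mp1)^\ma\gamma_\pm(w)=\kappa_\ma(w)^3$, and \eqref{FE} gives $\kappa_\ma(w)^3\kappa_\ma(1-w)=\rho_\ma(w)$. From \eqref{Ut}, \eqref{SF} and Lemma \ref{isolate} we obtain
\begin{equation}\label{SY}
\mathcal S_q(T)=\frac1q\sum_{r,a,b}C(r,a,b)\Lambda\bigl[\mathcal Y^*(w;r,a/b)\bigr]+O(q^\eps T^{-2}).
\end{equation}
The sum has $O(q^\eps)$ terms, and \eqref{Ybound} finishes the proof.

\section{Quadrilinear forms with Kloosterman sums}

In this section we prove Proposition \ref{short}. We use the following case of \cite[Theorem 2.1]{KSWX}.

\begin{proposition}[Kerr--Shparlinski--Wu--Xi]\label{kswx}
Let $(a,q)=1$, let $|\alpha_m|\leq1$, and let $I,J$ be intervals of $M$ and $L$ consecutive integers. Then
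\[
\frac1{q\sqrt{ML}}\sum_{m\in I}\sum_{l\in J}\alpha_mS(m,al;q)\ll q^\eps\Bigl(\frac{M^{1/2}}{q^{1/2}}+\min\Bigl(\frac1{L^{1/2}}+\frac{L^{1/2}}{q^{1/4}},\ \frac1{L^{1/4}}+\frac{L^{1/2}}{q^{1/2}}\Bigr)\Bigr).
\]
\end{proposition}

For primitive $\chi$ and all $m$, we have $\tau(\bar\chi)\chi(m)=\sum_x\bar\chi(x)e(mx/q)$. Hence, for all $m$ and $l$,
\[
K_q(ml)=\frac1{\sqrt q}\sums_{a\mods q}c_aS(m,al;q),\qquad c_a=\frac1q\sums_{\chi\mods q}\bar\chi(a)=\frac1q\sum_{r\mid(q,a-1)}\mu\Bigl(\frac qr\Bigr)\varphi(r).
\]
Here $\sum_a^*|c_a|\leq d(q)$. In particular $K_q(n)\ll q^\eps$ by Weil's bound, and this proves Proposition \ref{short} when $X\leq q^{5/6}$.

Let $X>q^{5/6}$, and assume that $L=X_4$ is the largest of the $X_i$. Then $L\geq q^{5/24}$ and $M=X/L\leq X^{3/4}$. We group $m=m_1m_2m_3$ and remove $m_4^{-w}$ by partial summation. It remains to show that
\[
\frac1{q\sqrt{ML}}\sum_{m\leq8M}\Bigl|\sum_{l\in J}S(m,al;q)\Bigr|\ll q^\eps\bigl((M/q)^{1/2}+q^{-1/12}\bigr)
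\]
for $(a,q)=1$ and any interval $J\subset[L,2L)$. The bounds of Proposition \ref{kswx} for the unnormalized sum increase with the length of $J$, so they apply here with $L$.

If $L\leq q^{1/3}$, the first entry of the minimum is $O(q^{-1/12})$. If $q^{1/3}\leq L\leq q^{5/6}$, the second entry is $O(q^{-1/12})$. If $L>q^{5/6}$, we open the Kloosterman sum and sum the geometric series, which gives $\sum_{l\in J}S(m,al;q)\ll q\log q$. The left-hand side is then $O(X^{1/2}L^{-1}\log q)=O(q^{-1/12}\log q)$. This completes the proof.

\section{Application to the fourth moment of Dirichlet $L$-functions}

In this section we prove Theorem \ref{main}.

\subsection{A decomposition of the moment}

Let $1\leq T\leq q$. Put
\[
H_\ma(w)=\rho_\ma(w)g(w)T^{1-2w},\qquad\Theta_\ma(v)=\frac{H_\ma(\frac12-v)-H_\ma(\frac12+v)}v.
\]
For $|\re v|\leq1$, the function $\Theta_\ma(v)$ is holomorphic and $O_A(T^2(1+|v|)^{-A})$. Define
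\[
\mathcal R_q(T)=\sum_\ma\tpi\int_{(3/4)}\frac{\mathcal F_\ma(w)H_\ma(w)}{w-\frac12}dw,\qquad\mathcal I_q(T)=\sum_\ma\tpi\int_{(0)}\mathcal F_\ma(\tfrac12+v)\Theta_\ma(v)dv.
\]
By \eqref{rho}, $H_\ma(\frac12)=1$ for \emph{both} parities. Move the contour in $\mathcal R_q(T)$ to $\re w=\frac14$ and use $\mathcal F_\ma(w)=\mathcal F_\ma(1-w)$. This gives
\begin{equation}\label{decomp}
\frac1q\sums_{\chi\mods q}|L(\tfrac12,\chi)|^4=\mathcal I_q(T)+2\mathcal R_q(T).
\end{equation}
By \eqref{SF}, we also have
\begin{equation}\label{RS}
\mathcal R_q(T)=\mathcal R_q(T_1)+2\int_T^{T_1}\mathcal S_q(t)\frac{dt}t.
\end{equation}

\begin{lemma}\label{tail}
We have
\begin{align}
\mathcal R_q(T)&\ll q^\eps\bigl(q^{1/4}T^{-3/4}+q^{-1/12}\bigr)&&\text{for }q^{1/3}\leq T\leq q,\label{R1}\\
\mathcal R_q(T)&\ll q^\eps\bigl(T^{-2}+q^{-1/14}\bigr)&&\text{for }1\leq T\leq q^{3/7}.\label{R2}
\end{align}
\end{lemma}

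\begin{proof}
Let $T\geq q^{1/3}$ and $X_0=q^2/T^2\leq q^{4/3}$. By \eqref{rho}, and by \eqref{FK} at $1-w$,
\[
\mathcal R_q(T)=\sum_\ma\tpi\int_{(2)}\frac{\rho_\ma(w)^2g(w)}{w-\frac12}\,\frac{X_0^{w-1/2}}{2\sqrt q}\sum_n\frac{d_4(n)}{n^w}\bigl(K_q(-n)+(-1)^\ma K_q(n)\bigr)dw.
\]
Write $n=m_1m_2m_3m_4$ and split the sum into dyadic boxes, with $X=X_1X_2X_3X_4$. Move the contour to $\re w=\frac12+\eps$ if $X\leq X_0$, and to $\re w=10$ otherwise. The boxes with $X>q^{3/2}$ contribute $O(q^{-1})$, since $K_q(n)\ll q^\eps$. By Proposition \ref{short}, the others contribute $O(q^\eps(X_0^{3/8}q^{-1/2}+q^{-1/12}))$. This proves \eqref{R1}.

For \eqref{R2}, take $T_1=q^{3/7}$ in \eqref{RS}, and apply \eqref{R1} and Proposition \ref{long}.
\end{proof}

\subsection{The balanced range}

We evaluate $\mathcal I_q(T)$ for small $T$ by the following form of a theorem of Duke, Friedlander and Iwaniec.

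\begin{proposition}\label{dfi}
For integers $a,b\geq1$ and $h\neq0$, there is a polynomial $\Pi_{a,b,h}$ in two variables, of degree at most $2$, with the following properties.

\emph{(1)} Let $X,Y\geq1/2$, and let $V$ be smooth and supported in $[X,2X]\times[Y,2Y]$, with $V^{(i,j)}\ll_{i,j}X^{-i}Y^{-j}$. Then
\begin{multline*}
\sum_{am\mp bn=h}d(m)d(n)V(am,bn)=\int_{x\mp y=h}V(x,y)\Pi_{a,b,h}(\log x,\log y)\,dx\\
+O\bigl((X+Y)^{1/4}(XY)^{1/4+\eps}\bigr).
\end{multline*}

\emph{(2)} Coefficient by coefficient, $\Pi_{a,b,h}\ll|abh|^\eps$, and $\Pi_{a,b,h\ell}-\Pi_{a,b,h}\ll|abh\ell|^\eps\ell^{-1}$ for primes $\ell\nmid ab$.
\end{proposition}

\begin{proof}
For $(a,b)=1$, part (1) is \cite[Theorem 1]{DFI}, with
\[
\Pi_{a,b,h}(\xi,\xi')=\frac1{ab}\sum_{c\geq1}\frac{(ab,c)S(h,0;c)}{c^2}(\xi-\lambda_{a,c})(\xi'-\lambda_{b,c}).
\]
The constants $\lambda_{a,c}\ll\log2ac$ do not depend on $h$. Part (2) follows from $|S(h,0;c)|\leq(h,c)$, and from $S(h\ell,0;c)=S(h,0;c)$ for $\ell\nmid c$. In general we divide the equation by $(a,b)$, and we put $\Pi_{a,b,h}=0$ if $(a,b)\nmid h$.
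\end{proof}

We shall not compute the main terms. It is enough to know how they change when $q$ is multiplied by a large prime.

\begin{lemma}\label{poly}
There is a polynomial $P$ of degree at most $4$, depending only on $q$ and $T$, such that
\[
\mathcal I_{q\ell}(T)=P(\log\ell)+O(T^2q^{-1/4+\eps})
\]
for $\ell=1$ and for every prime $\ell\in[q^6,2q^{10}]$.
\end{lemma}

\begin{proof}
Put $q'=q\ell$ and $G_\ma(w)=\pi^{-w}\Gamma(\frac{w+\ma}2)^2$. For $\chi$ primitive modulo $q'$, the function
\[
q'^{\,2z}G_\ma(w+z)G_\ma(1-w+z)L(w+z,\chi)^2L(1-w+z,\bar\chi)^2
\]
is entire and even in $z$. Integrating it against $e^{z^2}dz/z$, we find that
\begin{equation}\label{afe}
\mathcal I_{q'}(T)=\frac1{q'}\sums_{\chi\mods{q'}}\sum_{m,n}\frac{d(m)d(n)\chi(m)\bar\chi(n)}{\sqrt{mn}}\Omega_\ma\Bigl(\frac m{q'},\frac n{q'}\Bigr),
\end{equation}
where
\[
\Omega_\ma(x,y)=\frac2{(2\pi i)^2}\int_{(0)}\int_{(2)}\Theta_\ma(v)\frac{G_\ma(\frac12+z+v)G_\ma(\frac12+z-v)}{G_\ma(\frac12+v)G_\ma(\frac12-v)}x^{-z-v}y^{-z+v}e^{z^2}\frac{dz}z\,dv.
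\]
This weight does not depend on $q'$. Moving $(\re z,\re v)$ to $(\frac18,\frac38)$ or to $(\frac34,1)$ gives
\begin{equation}\label{Om}
x^iy^j\Omega_\ma^{(i,j)}(x,y)\ll_{i,j}T^2y^{1/4}\min(x^{-1/2},x^{-7/4}).
\end{equation}
The same bound holds with $x$ and $y$ interchanged on the right. Put $\Omega_\pm=(\Omega_0\pm\Omega_1)/2$ and
\[
\mathcal J(\ell)=\frac1q\sum_\pm\sum_{r\mid q}\mu\Bigl(\frac qr\Bigr)\varphi(r)\sum_{\substack{m\equiv\pm n\mods{r\ell}\\(mn,q)=1}}\frac{d(m)d(n)}{\sqrt{mn}}\Omega_\pm\Bigl(\frac m{q'},\frac n{q'}\Bigr).
\]

By orthogonality, $\mathcal I_q(T)=\mathcal J(1)$. For prime $\ell$, we add to \eqref{afe} the characters modulo $q'$ of conductor $q$. Their contribution is $O(T^2q^{1+\eps}/\ell)$, by the convexity bound on the lines $\re z=\eps$, $\re v=0$. Orthogonality then gives $1-1/\ell$ times the part of $\mathcal J(\ell)$ with $\ell\nmid mn$. In the remaining part $\ell$ divides both $m$ and $n$, so by \eqref{Om} it is $O(T^2q^{1+\eps}/\ell)$ as well. It therefore suffices to prove the stated formula for $\mathcal J(\ell)$, together with the bound $P(\log\ell)\ll T^2q^\eps$.

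Consider first the terms with the sign $+$ and $m=n$. We use
\[
\sum_{(n,q)=1}\frac{d(n)^2}{n^{1+2z}}=\frac{\zeta_q(1+2z)^4}{\zeta_q(2+4z)}
\]
and move the contour to $\re z=-\frac18$. The residue at $z=0$ is a polynomial in $\log\ell$ of degree at most $4$, with coefficients $O(T^2q^\eps)$. The remaining integral is $O(T^2q^{-1/4+\eps})$.

In all other terms, $m\mp n=hr\ell$ with $h\neq0$. With $\mu_2=\mu*\mu$, we write
\[
d(m)\delta_{(m,q)=1}=\sum_{a\mid(m,q^2)}\mu_2(a)d(m/a),
\]
and likewise for $n$ with a variable $b\mid q^2$. We apply a smooth dyadic partition of unity on $(0,\infty)^2$, localizing $m\asymp X$ and $n\asymp Y$, and then Proposition \ref{dfi}. By symmetry we may assume that $X\geq Y$. There are $O(X/r\ell)$ values of $h$. So, by \eqref{Om}, the error terms for a box with $Y\geq1/2$ add up to
\[
\ll(qX)^\eps\,T^2q'^{-1/4}\min\bigl((X/q')^{1/2},(X/q')^{-3/4}\bigr).
\]
If $Y<1/2$, the sum in Proposition \ref{dfi}(1) is empty and the integral is $O((qX)^\eps Y^{1/2})$. The last bound then holds with an additional factor $Y^{1/4}$. The total error is therefore $O(T^2q^{-1/4+\eps})$.

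After summing the partition and rescaling by $q'$, the main terms give
\[
\sum_\pm\sum_{r\mid q}\mu\Bigl(\frac qr\Bigr)\frac{\varphi(r)}q\sum_{a,b\mid q^2}\mu_2(a)\mu_2(b)\sum_{h\neq0}\int_{x\mp y=hr/q}\frac{\Omega_\pm(x,y)}{\sqrt{xy}}\Pi_{a,b,hr\ell}(\log q'x,\log q'y)\,dx.
\]
With $t=|h|r/q$, the integral is $O((q|h|)^\eps T^2\min(t^{-1/4},t^{-3/2}))$ by \eqref{Om}. Hence the whole expression converges absolutely and is $O(T^2q^\eps)$. For prime $\ell$, Proposition \ref{dfi}(2) allows us to replace $\Pi_{a,b,hr\ell}$ by $\Pi_{a,b,hr}$, at a cost of $O(T^2q^\eps/\ell)$. The result depends on $\ell$ only through $\log q'=\log q+\log\ell$, and it is a polynomial in $\log\ell$ of degree at most $2$.
\end{proof}

\subsection{End of the proof}

Take $T=q^{1/16}$, let $P$ be given by Lemma \ref{poly}, and put
\[
\Delta(x)=P(x)-\frac{\varphi^*(q)}qP_4(\log q+x;q).
\]
For $6\leq j\leq10$, choose a prime $\ell_j\in(q^j,2q^j]$. We evaluate the moment modulo $q\ell_j$ in two ways. By \eqref{decomp}, \eqref{R2} and Lemma \ref{poly},
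\[
\frac1{q\ell_j}\sums_{\chi\mods{q\ell_j}}|L(\tfrac12,\chi)|^4=P(\log\ell_j)+O(q^{-1/8+\eps}).
\]
By Theorem \ref{known}(2) and \eqref{stable}, the same quantity equals
\[
\frac{\varphi^*(q)}qP_4(\log q\ell_j;q)+O(q^{-1/8+\eps}),
\]
since $6\cdot11/448>1/8$. Hence $\Delta(\log\ell_j)\ll q^{-1/8+\eps}$.

The five numbers $\log\ell_j/\log q$ lie in $[6,11]$ and are at least $1/3$ apart. As $\Delta$ has degree at most $4$, Lagrange interpolation gives $\Delta(0)\ll q^{-1/8+\eps}$. Now \eqref{decomp} and Lemma \ref{poly} with $\ell=1$ yield
\begin{equation}\label{ER}
\frac{\varphi^*(q)}qE(q)=2\mathcal R_q(q^{1/16})+O(q^{-1/8+\eps}).
\end{equation}
Theorem \ref{main} follows from \eqref{R2}.

\section{The exceptional primes: proof of Theorem \ref{thin}}

Let $Q$ be large, let $q\in(Q,2Q]$ be prime, and let $1\leq T\leq Q$. In \eqref{SY}, every term has $r=1$, except the one with $(r,a,b)=(q,1,1)$. For that term we use $\mathcal Y^*(w;q,1)=\mathcal Y(w;q,1)-\mathcal Y^*(w;1,1)$ and \eqref{CY}. In level $1$ the basis $\mathcal B_k$ consists of Hecke eigenforms, and $\sum_h\lambda_f(qh)h^{-s}=(\lambda_f(q)-q^{-s})L(s,f)$. Writing $\omega_f=|\hat f(1)|^2$, and using \eqref{Ybound} for $r=1$, we obtain
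\begin{equation}\label{Sprime}
\mathcal S_q(T)\ll Q^\eps\Bigl(\frac1{Q^{1/2}}\Bigl|\sum_ki^k\alpha_k(\tfrac12)\sum_{f\in\mathcal B_k}\omega_fL(\tfrac12,f)^3\lambda_f(q)\Bigr|+\frac TQ+\frac1{T^2}\Bigr).
\end{equation}
We average this over a sparse set of primes by the method of Hal\'asz and Montgomery.

Fix a function $\phi(t)=\int\phi_1(y)\cos(ty)dy$, with $\phi_1$ smooth and compactly supported, such that $\phi\geq0$, $\phi\gg1$ on $[\frac12,2]$ and $\phi(0)=0$. For instance, take $t^2$ times the square of the Fourier transform of a narrow even bump function. We have $\sin(x\cos\vartheta)=-2\sum_ki^kJ_{k-1}(x)\cos((k-1)\vartheta)$ and $\int\phi_1=0$. Hence, for $K\geq2$,
\[
\sum_ki^k\phi\Bigl(\frac{k-1}K\Bigr)J_{k-1}(x)=-\frac12\int\phi_1(y)\sin\Bigl(x\cos\frac yK\Bigr)dy\ll\min\Bigl(1,\frac x{K^2}\Bigr).
\]
Formula \eqref{pet} holds also for $k=2$. With Weil's bound it gives, for distinct primes $q_1,q_2\in(Q,2Q]$,
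\[
\sum_k\phi\Bigl(\frac{k-1}K\Bigr)\sum_{f\in\mathcal B_k}\omega_f\lambda_f(q_1)\lambda_f(q_2)\ll\sum_{c\geq1}\frac{d(c)}{\sqrt c}\min\Bigl(1,\frac Q{cK^2}\Bigr)\ll\frac{Q^{1/2+\eps}}K.
\]
For $q_1=q_2$ the left-hand side is $O(K^{1+\eps})$, by Deligne's bound.

Let $\mathcal Q$ be a set of $R$ primes in $(Q,2Q]$, and put $X_f=\sum_{q\in\mathcal Q}z_q\lambda_f(q)$ with $|z_q|=1$. Then $|X_f|\leq2R$, and by positivity
\[
\sum_{K<k\leq2K}\sum_{f\in\mathcal B_k}\omega_f|X_f|^4\ll(KQ)^\eps R^2\Bigl(RK+\frac{R^2Q^{1/2}}K\Bigr).
\]
H\"older's inequality, with \eqref{old} and \eqref{L4}, now gives
\[
\sum_{K<k\leq2K}\sum_{f\in\mathcal B_k}\omega_f|L(\tfrac12,f)|^3|X_f|\ll(KQ)^\eps R\bigl(KR^{-1/4}+K^{1/2}Q^{1/8}\bigr).
\]
We choose the $z_q$ so as to remove the absolute values in \eqref{Sprime}, and we sum over dyadic $K$ using Lemma \ref{neumann}. This yields
\[
\frac1R\sum_{q\in\mathcal Q}|\mathcal S_q(T)|\ll Q^\eps\Bigl(\frac T{Q^{1/2}R^{1/4}}+\frac{T^{1/2}}{Q^{3/8}}+\frac1{T^2}\Bigr).
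\]

Finally, we combine this bound with \eqref{ER}, \eqref{RS} and \eqref{R1}, taking $T_1=Q^{(1+4\eta)/3}\leq Q^{4/9}$. We obtain
\[
\frac1R\sum_{q\in\mathcal Q}|E(q)|\ll Q^{-\eta+\eps/2}\Bigl(1+\frac{Q^{(28\eta-2)/3}}R\Bigr)^{1/4}.
\]
If $\mathcal Q$ is the set of primes counted in Theorem \ref{thin}, the left-hand side is $\gg Q^{-\eta+\eps}$. For large $Q$ this forces $R\leq Q^{(28\eta-2)/3}$, which completes the proof.

\begin{thebibliography}{99}

\bibitem{B1} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel and D. Mili\'cevi\'c, \emph{On moments of twisted $L$-functions}, Amer. J. Math. \textbf{139} (2017), 707--768.

\bibitem{B2} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel and D. Mili\'cevi\'c, \emph{Some applications of smooth bilinear forms with Kloosterman sums}, Proc. Steklov Inst. Math. \textbf{296} (2017), 18--29.

\bibitem{BHKM} V. Blomer, P. Humphries, R. Khan and M. Milinovich, \emph{Motohashi's fourth moment identity with non-archimedean test functions and applications}, Compos. Math. \textbf{156} (2020), 1004--1038.

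\bibitem{BK} V. Blomer and R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. \textbf{168} (2019), 1109--1177.

\bibitem{BM} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015), 453--516.

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005), 33--104.

\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982), 219--288.

\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{A quadratic divisor problem}, Invent. Math. \textbf{115} (1994), 209--217.

\bibitem{GWZ} P. Gao, X. Wu and L. Zhao, \emph{The mollified fourth moment of Dirichlet $L$-functions}, arXiv:2509.24690.

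\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. (2) \textbf{140} (1994), 161--181.

\bibitem{Iw} H. Iwaniec, \emph{Topics in classical automorphic forms}, Amer. Math. Soc., 1997.

\bibitem{Ju} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Institute and Springer, 1987.

\bibitem{KSWX} B. Kerr, I. E. Shparlinski, X. Wu and P. Xi, \emph{Bounds on bilinear forms with Kloosterman sums}, J. London Math. Soc. \textbf{108} (2023), 578--621; arXiv:2204.05038.

\bibitem{Kw} C.-H. Kwan, \emph{Spectral moment formulae for $GL(3)\times GL(2)$ $L$-functions III: the twisted case}, arXiv:2311.15417.

\bibitem{Mi} T. Miyake, \emph{Modular forms}, Springer, 1989.

\bibitem{Mo} Y. Motohashi, \emph{Spectral theory of the Riemann zeta-function}, Cambridge Univ. Press, 1997.

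\bibitem{Pe} I. Petrow, \emph{A twisted Motohashi formula and Weyl-subconvexity for $L$-functions of weight two cusp forms}, Math. Ann. \textbf{363} (2015), 175--216.

\bibitem{Wu} X. Wu, \emph{The fourth moment of Dirichlet $L$-functions at the central value}, Math. Ann. \textbf{387} (2023), 1199--1248; arXiv:2008.13407.

\bibitem{Y} M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions}, Ann. of Math. (2) \textbf{173} (2011), 1--50.

\end{thebibliography}

\end{document}
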